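\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{paragr}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\Hot}{\mathsf{Hot}}
\newcommand{\Ho}{\operatorname{Ho}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nCat}{n\text{-}\mathcal{C}at}

\title{The rigidity of the category of homotopy types}
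\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homotopy category of spaces, regarded as a bare category, is rigid in two senses. First, each of its self-equivalences is isomorphic to the identity in exactly one way. This is the ``inspiring assumption'' of Grothendieck's theory of modelizers. Second, every model category whose homotopy category is equivalent to it is Quillen equivalent to simplicial sets. This is the unstable counterpart of Schwede's rigidity theorem. Both results have analogues for truncated spaces, and they follow from a classification of the adjunctions whose left adjoint preserves the point. We also construct an exotic cocomplete $(\infty,1)$-category whose homotopy category is that of \emph{pointed} spaces. The main tools are wreath products and the Kan--Thurston theorem.
\end{abstract}

\maketitle
\tableofcontents

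\section*{Introduction}

By a theorem of Quillen \cite{Ill}, the nerve functor identifies a localization of the category of small categories with the homotopy category $\Hot$ of CW-complexes. In \emph{Pursuing Stacks} \cite{PS}, Grothendieck calls a \emph{modelizer} any category with a class of weak equivalences whose localization is equivalent to $\Hot$. A modelizer is usually studied in two stages. One first constructs an equivalence with $\Hot$, and one then looks for a model structure and a Quillen equivalence with simplicial sets. For small categories, the second stage is due to Thomason \cite{Th}.

The programme of Ara and Maltsiniotis on strict $n$-categories follows this pattern. In \cite{AM}, they conjecture that the Street nerve and the nerve of augmented directed complexes induce equivalences with $\Hot$ (Conjectures 7.4 and 5.11), and they take a step towards a model structure on strict $n$-categories that is Quillen equivalent to simplicial sets. The two conjectures were proved by Gagna \cite{Ga}, and the model structure has recently been constructed in \cite{OAI}.

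These theorems concern particular functors, and they leave two general questions aside. The first is whether the homotopy type of an object of a modelizer is well defined, since the definition of a modelizer does not specify an equivalence with $\Hot$. Grothendieck postulated that it is, in the form of his ``inspiring assumption'': the category of self-equivalences of $\Hot$ should be equivalent to the point \cite[\S28]{PS}. The second is whether an equivalence of categories with $\Hot$ determines the whole homotopy theory, that is, whether the Quillen equivalence of the second stage is automatic.

We answer both questions affirmatively. For $1\le m\le\infty$, let $\Hot_m$ be the full subcategory of $\Hot$ formed by the $m$-types, so that $\Hot_\infty=\Hot$.

\begin{thmA}
Every self-equivalence of the category $\Hot_m$ is isomorphic to the identity, by a unique isomorphism.
\end{thmA}

\begin{thmB}
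Let $\cC$ be a locally small cocomplete $(\infty,1)$-category. Every equivalence of categories $\Ho(\cC)\to\Hot_m$ is induced by an equivalence from $\cC$ to the $(\infty,1)$-category of $m$-types. Every model category whose homotopy category is equivalent to $\Hot$ is Quillen equivalent to simplicial sets.
\end{thmB}

The equivalences in these statements are not assumed to respect homotopy groups, suspensions or any other structure. Both theorems come from the following one.

\begin{thmC}
Let $R\colon\Hot_m\to\Hot$ be a functor admitting a left adjoint $L$ that preserves the point. Then $R$ is isomorphic either to the inclusion or to the functor $\pi_0$.
\end{thmC}

Base points cannot be added to Theorem B. In Appendix \ref{app}, we construct a cocomplete $(\infty,1)$-category whose homotopy category is that of pointed, possibly disconnected, spaces, and in which the suspension of $S^0$ is $S^1\vee S^2$.

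The proof of Theorem C runs as follows. The category $\Hot$ has few limits and colimits, so nothing forces $L$ to respect cell attachments, and we do not argue by induction on cells. We first show that the fundamental group of $LS^p$ is free, and that it is trivial for $p\ge2$. It follows that $R$ preserves aspherical spaces, and then that it preserves suitable covering spaces. Testing against the dihedral group of order $8$ shows that $\pi_1(LS^1)$ has rank $0$ or $1$. Rank $0$ gives the functor $\pi_0$. In rank $1$, the functor $R$ is the identity on aspherical spaces.

The central step is to deduce the same for $L$. As $R$ preserves products and coverings, it preserves wreath products. Maps into wreath products detect maps out of covering spaces, and this forces the universal covering of $LBG$ to be contractible. Finally, the Kan--Thurston theorem presents every connected space as a quotient of an aspherical one, by a universal property that holds in $\Hot$ itself. This extends the conclusion to all spaces.

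Let us mention the closest earlier work. The analogues of Theorem A for the derivator, the model category or the $(\infty,1)$-category of spaces follow from the universal properties established by Heller \cite{He}, Cisinski \cite{Ci}, Dugger \cite{Du} and Lurie \cite{Lu}. They apply to functors that carry coherence data, which an endofunctor of $\Hot$ does not. The stable analogue of Theorem B, for equivalences of triangulated categories, is Schwede's theorem \cite{Sch}, whose proof is of a quite different nature. To our knowledge, Theorems A and B were open. Our Lemma \ref{free} adapts Kan's theorem that cogroups in the category of groups are free \cite{Kan}, which underlies the study of adjoint functors on groups in \cite{Fr}. The idea of describing the homotopy category by groups with a perfect normal subgroup is due to Kan and Thurston \cite{KT} and to Baumslag, Dyer and Heller \cite{BDH}.

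\subsection*{Plan of the paper}
The first section fixes the notation and recalls what we need about coverings, wreath products and acyclic maps. In the second, we study the fundamental groups of the images of the spheres under $L$. The third section treats the behaviour of $R$ on covering spaces and separates the two cases of Theorem C. In the fourth, we determine $R$ and $L$ on aspherical spaces. Theorems C and A are proved in the fifth section. The last section contains the proof of Theorem B and the consequences for strict $n$-categories. The appendix is devoted to the pointed counterexample.

\section{Notation and terminology for homotopy types}

\begin{paragr}
Spaces have the homotopy type of CW-complexes, and a functorial CW-approximation is applied to products and mapping spaces when needed. Connected spaces are nonempty. We write $[X,Y]$ for the set of free homotopy classes. Unless it is said to be continuous, a \emph{map} is a morphism of $\Hot$. A map is \emph{trivial} if it factors through the point $*$. If $W$ is connected, then $[S^p,W]$ is the set of orbits of $\pi_1(W)$ on $\pi_p(W)$. An element of $\pi_p(W)$ is zero if and only if its free class is trivial.

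We fix $m$ with $1\le m\le\infty$. An \emph{$m$-type} is a space whose homotopy groups vanish above degree $m$. Products and coproducts of spaces are products and coproducts in $\Hot$ and in $\Hot_m$. Regarding sets as discrete spaces, we have
\[
[\pi_0K,Z]=\Hom(\pi_0K,\pi_0Z)=[K,\pi_0Z].
\]
Thus $\pi_0\colon\Hot_m\to\Hot$ does have a left adjoint preserving the point.
\end{paragr}

\begin{paragr}
Let $\cG$ be the category of groups and conjugacy classes of homomorphisms. For a connected space $X$, we have $[X,BG]=\cG(\pi_1X,G)$. In particular, $B$ identifies $\cG$ with the full subcategory of $\Hot_m$ formed by the connected aspherical spaces.
\end{paragr}

\begin{paragr}\label{cover}
Let $j\colon Y\to Z$ be a principal $G$-covering, classified by $q\colon Z\to BG$, and let $K$ be a connected space. The lifting properties of coverings give the following two facts.
\begin{itemize}
\item[(C1)] A map $K\to Z$ factors through $j$ if and only if its composite with $q$ is trivial.
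\item[(C2)] Two maps $x,x'\colon K\to Y$ satisfy $jx=jx'$ if and only if $x'=gx$ for some $g\in G$.
\end{itemize}
If $G$ acts on a space $Y$, we write $Y_{hG}$ for the homotopy quotient. Up to replacing $Y$ by $EG\times Y$, the map $Y\to Y_{hG}$ is a principal $G$-covering.
\end{paragr}

\begin{paragr}\label{wreath}
For a space $Y$, the group $G$ acts on the product $Y^G$ by $(gy)_h=y_{g^{-1}h}$. The \emph{wreath product} $Y\wr G$ is the space $(Y^G)_{hG}$, with its projection to $BG$. If $G$ acts on a space $E$, the continuous equivariant maps $E\to Y^G$ correspond to the continuous maps $\pr\colon E\to Y$, by the formula $x\mapsto(\pr(h^{-1}x))_{h\in G}$. Consequently, if the maps $\pr\circ h^{-1}$ exhibit $E$ as a product of copies of $Y$ in $\Hot$, then $E_{hG}$ is equivalent to $Y\wr G$ over $BG$.
\end{paragr}

\begin{lemma}\label{shapiro}
Let $Y$ be a connected space, $f\colon K\to BG$ a map, and $K'\to K$ the covering classified by $f$. Then $f$ has exactly one lift $K\to Y\wr G$ in $\Hot$ if and only if $[K',Y]$ has exactly one element.
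\end{lemma}

\begin{proof}
The fibre of $\Map(K,Y\wr G)\to\Map(K,BG)$ over $f$ is the space of equivariant maps $K'\to Y^G$, that is, $\Map(K',Y)$. The lifts of $f$ in $\Hot$ are therefore the orbits of $\pi_1(\Map(K,BG),f)$ on $[K',Y]$. A fixed point of $Y^G$ gives a section of the fibration, so one of these orbits has a single element.
\end{proof}

\begin{paragr}\label{acyclic}
A map between connected spaces is \emph{acyclic} if its homotopy fibre has the integral homology of a point. Acyclic maps are stable under composition and homotopy pullback. We shall use two classical results.
\begin{itemize}
\item[(A1)] For every connected space $X$, there exist a group $G$ and an acyclic map $BG\to X$ \cite{KT}.
\item[(A2)] If $t\colon X'\to X$ is acyclic, then for every space $W$ the map $t^*\colon[X,W]\to[X',W]$ is injective. Its image consists of the maps that kill the kernel of $\pi_1(t)$ \cite[\S3]{HH}.
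\end{itemize}
Statement (A2) does hold for free homotopy classes. Indeed, a homotopy pushout of $t$ is acyclic, so it is an equivalence as soon as it is injective on $\pi_1$. The pushout of $t$ along itself gives the injectivity of $t^*$, and the pushout along a map $X'\to W$ gives the description of the image.
\end{paragr}

\section{The images of the spheres}

\begin{paragr}\label{setup}
In this section and the next two, we fix a pair of adjoint functors
\[
L\colon\Hot\longrightarrow\Hot_m,\qquad R\colon\Hot_m\longrightarrow\Hot
\]
such that $L(*)\simeq *$. Two maps $LK\to Z$ and $K\to RZ$ that correspond under the adjunction are called \emph{adjoint}. The following properties are formal.
\begin{itemize}
\item[a)] $R$ preserves small products and $L$ preserves small coproducts.
\item[b)] $\pi_0RZ=[L(*),Z]=\pi_0Z$. In particular, $R$ preserves connectedness.
\item[c)] A map $K\to RZ$ is trivial if and only if its adjoint is trivial.
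\end{itemize}
\end{paragr}

\begin{lemma}\label{conn}
If $K$ is connected, then so is $LK$.
\end{lemma}

\begin{proof}
Let $\mathbf 2=\{0,1\}$, and let $Y$ be the component of $R\mathbf 2$ corresponding to $0$. Applying $R$ to the multiplication $\mathbf2\times\mathbf2\to\mathbf2$ gives a map $\mu\colon Y\times Y\to Y$. The identities $x\cdot0=0\cdot x=0$ and $x\cdot x=x$ show that $\mu$ is trivial on each factor and that its restriction to the diagonal is the identity.

For $p\ge1$, the group $\pi_p(Y\times Y)$ is generated by its two factors, so $\mu$ induces the trivial homomorphism on it. This homomorphism is bijective on the diagonal, so $\pi_p(Y)$ is trivial. Hence $Y$ is contractible, and by symmetry so is the other component of $R\mathbf2$. Thus $[LK,\mathbf2]=[K,\mathbf2]$ has two elements.
\end{proof}

\begin{paragr}
For $p\ge1$, put $A_p=\pi_1(LS^p)$. For every group $G$, the adjunction gives
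\begin{equation}\label{eqG}
[S^p,RBG]=\cG(A_p,G).
\end{equation}
We extend the word ``adjoint'' to elements of $\pi_p(RBG)$ and homomorphisms $A_p\to G$ whose classes correspond under this bijection.

If $M$ is an abelian group, then $BM$ is a group object of $\Hot_m$, so $RBM$ is a connected H-space. Its fundamental group acts trivially on its homotopy groups, and its multiplication induces their addition. Therefore \eqref{eqG} becomes an isomorphism of groups
\begin{equation}\label{eqM}
\pi_p(RBM)=\Hom(A_p,M),
\end{equation}
natural in $M$.
\end{paragr}

\begin{lemma}\label{free}
For every $p\ge1$, the group $A_p$ is free.
\end{lemma}

\begin{proof}
Put $A=A_p$. Let $j_1,j_2\colon A\to A*A$ be the inclusions of the free factors and $\pr_1,\pr_2\colon A*A\to A$ the projections. As $RB(A*A)$ is connected, there is a continuous map $w\colon S^p\vee S^p\to RB(A*A)$ whose restrictions to the two summands are adjoint to $j_1$ and $j_2$. Let $\delta\colon A\to A*A$ be adjoint to the composite of $w$ with the pinch map $S^p\to S^p\vee S^p$.

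The map $RB(\pr_1)\circ w$ is adjoint to the identity of $A$ on the first summand and trivial on the second. Its composite with the pinch map is thus adjoint to the identity. In other words, $\pr_1\delta$ is an inner automorphism of $A$, and the same holds for $\pr_2\delta$.

It follows that $\delta$ is injective. Its image meets each conjugate of a free factor trivially, since such a conjugate is killed by one of the two projections. By the Kurosh subgroup theorem, this image is free.
\end{proof}

\begin{prop}\label{Rasph}
The group $A_p$ is trivial for $p\ge2$. Consequently, $RBG$ is aspherical for every group $G$.
\end{prop}

\begin{proof}
Suppose that $p\ge2$ and that $A_p$ is nontrivial. By Lemma \ref{free}, there is a surjection $u\colon A_p\to\ZZ$. Let $D$ be the dihedral group of order $8$, generated by two involutions $r_1$ and $r_2$, and put $r_3=r_1r_2$, an element of order $4$. The centre $C$ of $D$ has order $2$, and $V=D/C$ is abelian.

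For $k=1,2,3$, the homomorphism $a\mapsto r_k^{u(a)}$ is an element of $\pi_p(RB\langle r_k\rangle)$ by \eqref{eqM}. Let $x_k$ be its image in the \emph{abelian} group $\pi_p(RBD)$, under a pointed representative of $RB\langle r_k\rangle\to RBD$. Then $2x_1=2x_2=0$. On the other hand, $2x_3\neq0$, because this element is adjoint to the nontrivial homomorphism $a\mapsto r_3^{2u(a)}$.

Put $y=x_1+x_2-x_3$. By the naturality of \eqref{eqM}, the image of $y$ in $\pi_p(RBV)=\Hom(A_p,V)$ is zero; the choices of representatives play no role here, since $\pi_1(RBV)$ acts trivially. Hence $y$ is adjoint to a homomorphism with values in $C$. Up to the action of $\pi_1(RBD)$, the element $y$ therefore comes from $\pi_p(RBC)=\Hom(A_p,C)$, and so $2y=0$. But $2y=-2x_3$, a contradiction.

The second assertion follows from the first and \eqref{eqG}.
\end{proof}

\begin{paragr}
We put $\Gamma(G)=\pi_1(RBG)$. This defines a functor $\Gamma\colon\cG\to\cG$ that preserves products, and $RBG=B\Gamma(G)$. The conjugacy classes of $\Gamma(G)$ form the set $\cG(A_1,G)$, and $\Gamma(M)=\Hom(A_1,M)$ for $M$ abelian.
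\end{paragr}

\section{The right adjoint and covering spaces}

\begin{paragr}
By a \emph{$G$-space} we shall mean a connected $m$-type $Y$ with an action of the group $G$ that has a fixed point. Then $Y_{hG}$ is an $m$-type, and $q\colon Y_{hG}\to BG$ has a section. We denote by
\[
E_Y\longrightarrow R(Y_{hG})
\]
the principal $\Gamma(G)$-covering classified by $Rq$. Since $Rq$ has a section, it is surjective on $\pi_1$, and $E_Y$ is connected. Each $g\in G$ defines an element $Rg$ of the group $\Aut(RY)$ of automorphisms of $RY$ in $\Hot$.
\end{paragr}

\begin{prop}\label{Rcover}
Let $Y$ be a $G$-space. There is an isomorphism $a\colon RY\to E_Y$ in $\Hot$ that commutes with the maps to $R(Y_{hG})$. The image of the homomorphism
\[
\theta_Y\colon\Gamma(G)\longrightarrow\Aut(RY),\qquad\gamma\longmapsto a^{-1}\gamma a,
\]
is the set of the $Rg$, for $g\in G$.
\end{prop}

\begin{proof}
Put $Z=Y_{hG}$, and let $K$ be a connected space, so that $LK$ is connected too. By (C1) and \ref{setup}, the following conditions on a map $x\colon K\to RZ$, with adjoint $x'\colon LK\to Z$, are equivalent:
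\begin{itemize}
\item $x$ factors through $E_Y$;
\item $Rq\circ x$ is trivial;
\item $q\circ x'$ is trivial;
\item $x'$ factors through $Y$;
\item $x$ factors through $RY$.
\end{itemize}
Taking $K=RY$ and $K=E_Y$, we obtain maps $a\colon RY\to E_Y$ and $b\colon E_Y\to RY$ over $RZ$.

By (C2), two maps $K\to E_Y$ with the same image in $[K,RZ]$ differ by an element of $\Gamma(G)$. By (C2) applied to their adjoints, two maps $K\to RY$ with the same image differ by some $Rg$. So the endomorphisms of $E_Y$ over $RZ$ are exactly the classes of the deck transformations, and those of $RY$ are exactly the $Rg$. In particular $ab$ and $ba$ are invertible, hence so is $a$. Conjugation by $a$ identifies the two sets of endomorphisms.
\end{proof}

We fix such an isomorphism $a$ for every $G$-space.

\begin{lemma}\label{nat}
Let $f\colon G\to G'$ be a homomorphism, $Y$ a $G$-space, $Y'$ a $G'$-space, and $h\colon Y\to Y'$ a continuous $f$-equivariant map. There is a representative $v\colon\Gamma(G)\to\Gamma(G')$ of $\Gamma(f)$ such that
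\[
Rh\circ\theta_Y(\gamma)=\theta_{Y'}(v(\gamma))\circ Rh\qquad\text{for all }\gamma\in\Gamma(G).
\]
\end{lemma}

\begin{proof}
The map $R(Y_{hG})\to R(Y'_{hG'})$ lies over $RBf$. A continuous representative of it therefore lifts to a continuous map $k\colon E_Y\to E_{Y'}$, which is equivariant along a representative $v$ of $\Gamma(f)$. The maps $ka$ and $a\circ Rh$ from $RY$ to $E_{Y'}$ have the same image in $[RY,R(Y'_{hG'})]$. By (C2), after composing $k$ with a deck transformation and conjugating $v$ accordingly, we may assume that $ka=a\circ Rh$. The formula then expresses the equivariance of $k$.
\end{proof}

\begin{paragr}\label{faithful}
We say that $G$ \emph{acts faithfully on $RY$} if $g\mapsto Rg$ is injective. In this case, we regard $\theta_Y$ as a surjective homomorphism $\Gamma(G)\to G$.

For example, let $Y$ be a connected $m$-type such that $RY$ is not contractible. Then $G$ acts faithfully on $R(Y^G)=(RY)^G$. Otherwise two distinct projections $(RY)^G\to RY$ would be homotopic, and the identity of $RY$ would be trivial.
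\end{paragr}

\begin{prop}\label{rank0}
If $A_1$ is trivial, then $R\simeq\pi_0$.
\end{prop}

\begin{proof}
The group $\Gamma(\ZZ/2)$ is trivial, so it does not surject onto $\ZZ/2$. By \ref{faithful}, $RY$ is contractible for every connected $m$-type $Y$. If $K$ is connected, then $[LK,LK]=[K,RLK]$ thus has one element, and $LK$ is contractible. As $L$ preserves coproducts, the natural map $\pi_0K\to K$ induces an isomorphism $\pi_0K\simeq L(\pi_0K)\to LK$ for every space $K$. Hence $L\simeq\pi_0$, and $R\simeq\pi_0$.
\end{proof}

\begin{prop}\label{rank1}
The free group $A_1$ has rank at most $1$.
\end{prop}

\begin{proof}
Let $\ZZ/2$ act on $(\ZZ/2)^2$ by exchanging the factors. The semidirect product is the dihedral group $D$ of order $8$. Let $s\colon\ZZ/2\to D$ be the section and $z\colon\ZZ/2\to D$ the inclusion of the centre. The elements $s(1)$ and $z(1)s(1)$ are conjugate in $D$.

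Put $W=\Gamma(\ZZ/2)=\Hom(A_1,\ZZ/2)$. Proposition \ref{Rcover}, applied to $Y=B((\ZZ/2)^2)$, gives an exact sequence
\[
1\longrightarrow W^2\longrightarrow\Gamma(D)\longrightarrow W\longrightarrow1
\]
in which each element of $W$ acts on $W^2$ as the identity or as the exchange of factors. The sequence is split by a representative $\sigma$ of $\Gamma(s)$.

Suppose that $A_1$ has rank at least $2$. Then $W$ has more than two elements, so some nonzero $u\in W$ acts trivially on $W^2$. The element $\gamma=\sigma(u)$ commutes with $W^2$ and with $\sigma(W)$, so it is central in $\Gamma(D)$. It is adjoint to $s\circ u\colon A_1\to D$.

Consider the homomorphism $\mu\colon\ZZ/2\times D\to D$ given by $\mu(i,d)=z(i)d$. Its restriction to $D$ is the identity, so $\Gamma(\mu)$ has a representative $\nu\colon W\times\Gamma(D)\to\Gamma(D)$ whose restriction to $\Gamma(D)$ is the identity. The element $c=\nu(u,1)$ is adjoint to $z\circ u$, so $c\ne1$. The element $c\gamma=\nu(u,\gamma)$ is adjoint to the homomorphism $x\mapsto z(u(x))\,s(u(x))$, which is conjugate to $s\circ u$. Hence $c\gamma$ is conjugate to $\gamma$. As $\gamma$ is central, this forces $c=1$, a contradiction.
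\end{proof}

\section{The case of aspherical spaces}

\begin{paragr}\label{gen}
In this section, we assume that $A_1$ is infinite cyclic, and we identify it with $\ZZ$. Then $\Gamma(M)=M$, naturally in the abelian group $M$. Let $e$ be the generator $1$ of $\Gamma(\ZZ)=\ZZ$; it is adjoint to the identity of $\ZZ$. If $\gamma\in\Gamma(G)$ is adjoint to $f\colon\ZZ\to G$, then $\gamma$ is conjugate to $v(e)$ for every representative $v$ of $\Gamma(f)$.
\end{paragr}

\begin{lemma}\label{thetaiso}
Let $Y$ be a $G$-space such that $G$ acts faithfully on $RY$. Then $\theta_Y\colon\Gamma(G)\to G$ is an isomorphism.
\end{lemma}

\begin{proof}
We know that $\theta_Y$ is surjective. Let $\gamma$ be in its kernel, and let $f\colon\ZZ\to G$ be adjoint to $\gamma$. Denote by $f^*Y$ the space $Y$ with $\ZZ$ acting through $f$. Lemma \ref{nat}, applied to the identity $f^*Y\to Y$, gives $\theta_{f^*Y}(e)=\theta_Y(v(e))$. This is the identity, since $v(e)$ is conjugate to $\gamma$.

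As $e$ generates $\Gamma(\ZZ)$, the homomorphism $\theta_{f^*Y}$ is trivial. By Proposition \ref{Rcover}, its image contains $R(f(1))$. Faithfulness gives $f(1)=1$, and hence $\gamma=1$.
\end{proof}

\begin{prop}\label{Gammaid}
The functor $\Gamma\colon\cG\to\cG$ is isomorphic to the identity.
\end{prop}

\begin{proof}
Let $\ZZ[G]$ be the free abelian group on $G$, with $G$ acting by left translation, and consider the $G$-space $Y_G=B\ZZ[G]$. By \ref{gen}, we have $RY_G=B\ZZ[G]$, and $Rg$ induces the translation by $g$ on $\pi_1$. Thus $G$ acts faithfully on $RY_G$, and $\theta_G=\theta_{Y_G}\colon\Gamma(G)\to G$ is an isomorphism.

Let $f\colon G\to G'$ be a homomorphism. Apply Lemma \ref{nat} to the induced map $Y_G\to Y_{G'}$, pass to fundamental groups, and evaluate on the basis element $1\in\ZZ[G]$. This gives $f\circ\theta_G=\theta_{G'}\circ v$ for a representative $v$ of $\Gamma(f)$. So $\theta$ is natural in $\cG$.
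\end{proof}

\begin{prop}\label{Lasph}
For every group $G$, the counit $\varepsilon\colon LRBG\to BG$ is an isomorphism.
\end{prop}

\begin{proof}
The space $LRBG$ is connected. By Proposition \ref{Gammaid}, for every group $H$ the map
\[
\varepsilon^*\colon[BG,BH]\longrightarrow[LRBG,BH]=[RBG,RBH]
\]
is bijective. By the Yoneda lemma in $\cG$, the map $\varepsilon$ induces an isomorphism on fundamental groups. The covering $U$ that it classifies is therefore the universal covering of $LRBG$, and we have to show that $U$ is contractible.

Let $Y$ be a connected $m$-type. We claim that $R(Y\wr G)$ is equivalent to $RY\wr\Gamma(G)$ over $B\Gamma(G)$. Apply Proposition \ref{Rcover} to the $G$-space $Y^G$. The $\Gamma(G)$-covering $E$ of $R(Y\wr G)$ is isomorphic in $\Hot$ to $(RY)^G$. If $RY$ is contractible, the claim follows at once. Otherwise, by \ref{faithful} and Lemma \ref{thetaiso}, there is an isomorphism $\theta\colon\Gamma(G)\to G$ such that each $\gamma\in\Gamma(G)$ acts on $E$, up to homotopy, as the permutation of the factors defined by $\theta(\gamma)$. Let $\pr\colon E\to RY$ be the projection onto the factor indexed by $1$. The maps $\pr\circ\gamma^{-1}$ run through all the projections, each exactly once, and the claim follows from \ref{wreath}.

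The covering classified by the identity of $B\Gamma(G)$ is contractible, and $RY$ is connected. By Lemma \ref{shapiro} and the claim, the identity of $RBG$ has exactly one lift to $R(Y\wr G)$ in $\Hot$. By adjunction, $\varepsilon$ has exactly one lift to $Y\wr G$. By Lemma \ref{shapiro} again, $[U,Y]$ has exactly one element. Since $U$ is a connected $m$-type, we may take $Y=U$, which shows that $U$ is contractible.
\end{proof}

\section{The adjunctions and the self-equivalences of $\Hot$}

\begin{thm}\label{thmC}
Let $R\colon\Hot_m\to\Hot$ be a functor admitting a left adjoint $L$ such that $L(*)\simeq*$. Then $R$ is isomorphic either to the inclusion or to $\pi_0$.
\end{thm}

\begin{proof}
By Lemma \ref{free} and Propositions \ref{rank0} and \ref{rank1}, we may assume that $A_1$ is infinite cyclic. Propositions \ref{Gammaid} and \ref{Lasph} then give isomorphisms $LBG\simeq LRBG\simeq BG$, natural for $G$ in $\cG$. We obtain bijections
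\[
\psi\colon[BG,RZ]\longrightarrow[BG,Z],
\]
natural for $G$ in $\cG$ and $Z$ in $\Hot_m$. By \ref{setup}, a map $f$ is trivial if and only if $\psi(f)$ is. Now a map out of $BG$ kills an element $g\in G$ exactly when its composite with the corresponding map $B\ZZ\to BG$ is trivial. So $f$ and $\psi(f)$ kill the same elements of $G$.

For every connected space $X$, choose an acyclic map $t\colon BG\to X$, using (A1). By (A2), $\psi$ restricts to a bijection
\[
\psi_X\colon[X,RZ]\longrightarrow[X,Z],\qquad\text{characterized by}\qquad\psi_X(f)\,t=\psi(ft).
\]
It is natural in $Z$.

Let us check that it is natural in $X$. Let $v\colon X'\to X$ be a map of connected spaces, and let $t'\colon BG'\to X'$ be the chosen acyclic map. Form the homotopy pullback $P$ of $vt'$ and $t$. The projection $P\to BG'$ is acyclic. Choosing an acyclic map $BG''\to P$, we obtain an acyclic map $k\colon BG''\to BG'$ and a map $w\colon BG''\to BG$ such that $vt'k=tw$. For $f\colon X\to RZ$, the naturality of $\psi$ gives
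\[
\psi_{X'}(fv)\,t'k=\psi(fvt'k)=\psi(ftw)=\psi_X(f)\,tw=\psi_X(f)\,v\,t'k.
\]
Since $t'k$ is acyclic, (A2) yields $\psi_{X'}(fv)=\psi_X(f)\,v$.

Taking products over components, we extend $\psi_X$ to a bijection $[X,RZ]\simeq[X,Z]$, natural for all spaces $X$ and all $m$-types $Z$. The Yoneda lemma concludes the proof.
\end{proof}

\begin{prop}\label{centre}
The identity functor of $\Hot_m$ has no nontrivial automorphism.
\end{prop}

\begin{proof}
Let $\alpha$ be such an automorphism, and write $\alpha_G$ for the automorphism of $G$ in $\cG$ that it induces. Then $\alpha_\ZZ$ is multiplication by a sign $\epsilon$. By naturality with respect to the homomorphisms $\ZZ\to M$, so is $\alpha_M$ for every abelian group $M$.

Let $G$ be a group, and put $H=\ZZ[G]\rtimes G$. By naturality with respect to $\ZZ[G]\to H$, the class $\alpha_H$ has a representative $\beta$ whose restriction to $\ZZ[G]$ is multiplication by $\epsilon$. By naturality with respect to $H\to G$, the automorphism $\bar\beta$ that $\beta$ induces on $G$ represents $\alpha_G$. For $g\in G$ and $x\in\ZZ[G]$, we have
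\[
\epsilon\,(g\cdot x)=\beta(gxg^{-1})=\bar\beta(g)\cdot(\epsilon x).
\]
Hence $\bar\beta(g)=g$, and $\alpha_{BG}$ is the identity.

If $X$ is a connected $m$-type and $t\colon BG\to X$ is acyclic, then $\alpha_Xt=t\,\alpha_{BG}=t$. So $\alpha_X$ is the identity by (A2). The general case follows by naturality with respect to the inclusions of components.
\end{proof}

\begin{thm}\label{thmA}
Every self-equivalence of $\Hot_m$ is isomorphic to the identity, by a unique isomorphism.
\end{thm}

\begin{proof}
Let $F$ be a self-equivalence, and let $R$ be its composite with the inclusion $\Hot_m\to\Hot$. This functor has a left adjoint, namely the $m$-th Postnikov section followed by a quasi-inverse of $F$. The left adjoint preserves the point, which is the terminal object. As $R$ is fully faithful, it is not isomorphic to $\pi_0$. Theorem \ref{thmC} shows that $F$ is isomorphic to the identity, and Proposition \ref{centre} gives the uniqueness.
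\end{proof}

\section{The models of the homotopy category}

It remains to show that the functor $\pi_0$ cannot arise from a cocomplete $(\infty,1)$-category. The reason is that $\Hot$ has no genuine wedge of two circles.

\begin{lemma}\label{nowedge}
There is no $m$-type $P$ with two maps $a,b\colon S^1\to P$ inducing, for every $m$-type $Z$, a bijection
\[
[P,Z]\longrightarrow[S^1,Z]\times_{\pi_0Z}[S^1,Z].
\]
\end{lemma}

\begin{proof}
Suppose that $P$ exists. Taking $Z=\{0,1\}$ shows that it is connected. Choose elements of $\pi_1P$ representing $a$ and $b$, and denote them by the same letters. Let $c$ be a $3$-cycle in the symmetric group $\mathfrak S_3$. Taking $Z=B\langle c\rangle$, we find homomorphisms $\rho,\rho'\colon\pi_1P\to\langle c\rangle$ with
\[
\rho(a)=\rho(b)=c,\qquad\rho'(a)=c^{-1},\qquad\rho'(b)=c.
\]
As $c$ and $c^{-1}$ are conjugate in $\mathfrak S_3$, injectivity for $Z=B\mathfrak S_3$ implies that $\rho$ and $\rho'$ are conjugate in $\mathfrak S_3$. This is impossible, since $\rho(a)=\rho(b)$ and $\rho'(a)\ne\rho'(b)$.
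\end{proof}

\begin{thm}\label{thmB}
Let $\cC$ be a locally small cocomplete $(\infty,1)$-category, $\Phi\colon\Ho(\cC)\to\Hot_m$ an equivalence of categories, and $t$ an object of $\cC$ such that $\Phi(t)\simeq*$. Then $\Map_\cC(t,-)$ is an equivalence from $\cC$ to the $(\infty,1)$-category of $m$-types. The functor it induces on homotopy categories is isomorphic to $\Phi$, by a unique isomorphism.
\end{thm}

\begin{proof}
Let $\cS$ be the $(\infty,1)$-category of spaces. The functor $\Map_\cC(t,-)\colon\cC\to\cS$ has a left adjoint $K\mapsto K\otimes t$, which sends the point to $t$ \cite[\S4.4.4]{Lu}. Passing to homotopy categories and identifying $\Ho(\cC)$ with $\Hot_m$ by $\Phi$, we obtain an adjunction $(L,R)$ to which Theorem \ref{thmC} applies.

Suppose that $R\simeq\pi_0$, so that all the spaces $\Map_\cC(t,Z)$ are discrete up to homotopy. Let $X$ be an object corresponding to $S^1$, choose a morphism $t\to X$, and form the pushout $P=X\amalg_tX$ in $\cC$. The space $\Map_\cC(P,Z)$ is the homotopy fibre product of two copies of $\Map_\cC(X,Z)$ over $\Map_\cC(t,Z)$. As the base is discrete, $\pi_0$ preserves this fibre product. Thus $\Phi(P)$ contradicts Lemma \ref{nowedge}.

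So $R$ is isomorphic to the inclusion, and in particular it is fully faithful. The counit $\Map_\cC(t,Z)\otimes t\to Z$ is then invertible in $\Ho(\cC)$, hence in $\cC$. Therefore $\Map_\cC(t,-)$ is fully faithful. Its essential image consists of the $m$-types, and it induces a functor isomorphic to $\Phi$. The isomorphism is unique by Proposition \ref{centre}.
\end{proof}

\begin{cor}\label{quillen}
Let $\cM$ be a complete and cocomplete model category whose homotopy category is equivalent to $\Hot$. There exists a left Quillen functor from simplicial sets to $\cM$ that sends the point to a terminal object of $\Ho(\cM)$, and every such functor is a left Quillen equivalence.
\end{cor}

\begin{proof}
Let $t$ be a cofibrant object that is terminal in $\Ho(\cM)$. A cosimplicial resolution of $t$ defines a left Quillen functor sending the point to $t$ \cite[Chapter 5]{Hov}. For any such functor, the derived right adjoint is the homotopy function complex out of $t$.

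Theorem \ref{thmC} applies to the derived adjunction. Homotopy function complexes turn homotopy pushouts into homotopy pullbacks, so the case of $\pi_0$ is excluded as in the preceding proof. The derived right adjoint is therefore an equivalence of categories.
\end{proof}

\begin{rem}
Some assumption of existence of colimits is needed in Theorem \ref{thmB}, as one sees by taking for $\cC$ the ordinary category $\Hot$.
\end{rem}

\begin{paragr}
We return to the setting of \cite{AM}. For $1\le n\le\infty$, let $\nCat$ be the category of small strict $n$-categories, and let $\cC_{\mathrm{da}}$ be that of augmented directed complexes. Their weak equivalences are the morphisms whose nerve is a simplicial weak equivalence. By \cite{Ga}, the nerves induce equivalences from $\Ho(\nCat)$ and $\Ho(\cC_{\mathrm{da}})$ to $\Hot$.
\end{paragr}

\begin{cor}
Any two equivalences from the localization of a modelizer to $\Hot$ are isomorphic, by a unique isomorphism. In particular, the nerves give the only equivalences from $\Ho(\nCat)$ and $\Ho(\cC_{\mathrm{da}})$ to $\Hot$. The dualities of strict $n$-categories and of augmented directed complexes induce functors canonically isomorphic to the identity of these two localizations.
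\end{cor}

\begin{proof}
The first two assertions follow from Theorem \ref{thmA}. The dualities of $\nCat$ preserve weak equivalences by \cite{AMn}. Those of $\cC_{\mathrm{da}}$ then do so by \cite[Proposition 3.13 and Corollary 7.6]{AM}. Being involutions, they induce self-equivalences of the localizations, and Theorem \ref{thmA} applies again.
\end{proof}

\appendix

\section{An exotic model of the pointed homotopy category}\label{app}

Let $\cS_\bullet$ be the $(\infty,1)$-category of pointed spaces, not necessarily connected, and let $\Hot_\bullet$ be its homotopy category. We show that Theorem \ref{thmB} has no analogue for $\Hot_\bullet$. We work with compactly generated spaces and write $\Map_\bullet$ for spaces of pointed maps.

\begin{paragr}
For a pointed space $Z$, let $\Lambda Z$ be the topological monoid of null-homotopic Moore loops of $Z$. For pointed CW-complexes $X$ and $Z$, put
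\[
\Map'(X,Z)=\Map_\bullet(X,Z)\times\Map_\bullet(\pi_0X,\Lambda Z).
\]
For $(f,\varphi)\in\Map'(X,Y)$ and $(g,\psi)\in\Map'(Y,Z)$, put
\[
(g,\psi)\circ(f,\varphi)=\bigl(gf,\ x\mapsto\psi(f_*x)\cdot g(\varphi(x))\bigr).
\]
This composition is continuous and associative, with units $(\mathrm{id},1)$. Let $\cC$ be the $(\infty,1)$-category associated with the resulting topological category. The second factor of $\Map'(X,Z)$ is connected, so $\Ho(\cC)=\Hot_\bullet$.
\end{paragr}

\begin{prop}
The $(\infty,1)$-category $\cC$ is cocomplete, and it is not equivalent to $\cS_\bullet$.
\end{prop}

\begin{proof}
Wedges are coproducts in $\cC$, and the point is a zero object. For cocompleteness it is thus enough to construct pushouts \cite[\S4.4.2]{Lu}. A span in $\cC$ is determined up to equivalence by its image in $\Ho(\cC)$. We may therefore assume that it is given by cellular pointed maps $X\leftarrow W\to Y$, with trivial second components.

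Let $P$ be the reduced double mapping cylinder of this span, and $Q$ that of $\pi_0X\leftarrow\pi_0W\to\pi_0Y$. Then $Q$ is a pointed graph with $\pi_0Q=\pi_0P$. The homotopy fibre product of $\Map'(X,Z)$ and $\Map'(Y,Z)$ over $\Map'(W,Z)$ is
\[
\Map_\bullet(P,Z)\times\Map_\bullet(Q,\Lambda Z).
\]
Choose a spanning forest $F\subset Q$, so that $Q/F$ is a wedge of circles, and put $P'=P\vee\Sigma(Q/F)$. Since $Q/F$ is connected, the inclusion of $\Sigma(Q/F)$ corresponds to a pointed map $\varphi\colon Q/F\to\Lambda P'$. Together with the inclusion of $P$, it defines a cocone with vertex $P'$. Composition with this cocone is the map
\begin{align*}
\Map_\bullet(P,Z)\times\Map_\bullet(\Sigma(Q/F),Z)\times\Map_\bullet(\pi_0Q,\Lambda Z)
&\longrightarrow\Map_\bullet(P,Z)\times\Map_\bullet(Q,\Lambda Z),\\
(g,g',\psi)&\longmapsto\bigl(g,\ \psi\cdot(g'\varphi)\bigr).
\end{align*}
The restriction $\Map_\bullet(Q,\Lambda Z)\to\Map_\bullet(F,\Lambda Z)$ is a fibration of grouplike monoids. The map $g'\mapsto g'\varphi$ is a weak equivalence onto its fibre $\Map_\bullet(Q/F,\Lambda Z)$, and $\psi\mapsto\psi|_F$ is a weak equivalence onto its base. So the displayed map is a weak equivalence, and $P'$ is a pushout in $\cC$. For the span $*\leftarrow S^0\to*$, this shows that the suspension of $S^0$ in $\cC$ is $S^1\vee S^2$.

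Next, $S^0$ is, up to isomorphism, the only nonzero object $S$ of $\Hot_\bullet$ such that every nonzero map to $S$ has a section. It clearly has this property. Conversely, let $S$ have it, and let $S_+$ be $S$ with a new disjoint base point. The map $S_+\to S$ is nonzero, and the existence of a section shows that the base component of $S$ is contractible. Then $S$ has another component, so there is a nonzero map $S^0\to S$, and $S$ is a nonzero retract of $S^0$.

An equivalence $\cC\to\cS_\bullet$ would therefore send $S^0$ to $S^0$, and hence $S^1\vee S^2$ to $S^1$. This is impossible: in $\Hot_\bullet$, the first space has an idempotent endomorphism other than zero and the identity, and the second has none.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} D.~Ara and G.~Maltsiniotis, \emph{Le type d'homotopie de la $\infty$-cat\'egorie associ\'ee \`a un complexe simplicial}, arXiv:1503.02720.

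\bibitem{AMn} D.~Ara and G.~Maltsiniotis, \emph{Comparaison des nerfs $n$-cat\'egoriques}, arXiv:2010.00266.

\bibitem{BDH} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem{Ci} D.-C.~Cisinski, \emph{Propri\'et\'es universelles et extensions de Kan d\'eriv\'ees}, Theory Appl. Categ. \textbf{20} (2008), 605--649.

\bibitem{Du} D.~Dugger, \emph{Universal homotopy theories}, Adv. Math. \textbf{164} (2001), 144--176.

\bibitem{Fr} P.~Freyd, \emph{Algebra valued functors in general and tensor products in particular}, Colloq. Math. \textbf{14} (1966), 89--106.

\bibitem{Ga} A.~Gagna, \emph{Strict $n$-categories and augmented directed complexes model homotopy types}, Adv. Math. \textbf{331} (2018), 542--564.

\bibitem{PS} A.~Grothendieck, \emph{Pursuing Stacks}, manuscript, 1983; arXiv:2111.01000.

\bibitem{HH} J.-C.~Hausmann and D.~Husemoller, \emph{Acyclic maps}, Enseign. Math. (2) \textbf{25} (1979), 53--75.

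\bibitem{He} A.~Heller, \emph{Homotopy theories}, Mem. Amer. Math. Soc. \textbf{71} (1988), no.~383.

\bibitem{Hov} M.~Hovey, \emph{Model categories}, Math. Surveys Monogr. \textbf{63}, Amer. Math. Soc., 1999.

\bibitem{Ill} L.~Illusie, \emph{Complexe cotangent et d\'eformations II}, Lecture Notes in Math. \textbf{283}, Springer, 1972.

\bibitem{Kan} D.~M.~Kan, \emph{On monoids and their dual}, Bol. Soc. Mat. Mexicana (2) \textbf{3} (1958), 52--61.

\bibitem{KT} D.~M.~Kan and W.~P.~Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem{Lu} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. \textbf{170}, Princeton Univ. Press, 2009.

\bibitem{OAI} OpenAI, \emph{Thomason model structures in every strict higher dimension}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Sch} S.~Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math. (2) \textbf{166} (2007), 837--863.

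\bibitem{Th} R.~W.~Thomason, \emph{Cat as a closed model category}, Cahiers Topologie G\'eom. Diff\'erentielle \textbf{21} (1980), 305--324.

\end{thebibliography}

\end{document}
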